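\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\fg}{\mathfrak{g}}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Int}{Int}

\begin{document}

\title[David Surgery and Parabolic Multibrot Sets]{David Surgery and\\ Parabolic Multibrot Sets}
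\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, in every degree, the connectedness locus of bicritical rational maps with a fixed point of multiplier one is homeomorphic to the Multibrot set. In degree two, this was conjectured by Milnor and proved by Petersen and Roesch. We also show, in all degrees, that the homeomorphism is the uniform limit of the Douady--Hubbard homeomorphisms as an attracting multiplier increases to one.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A polynomial with connected Julia set consists of two dynamical systems: its restriction to the filled Julia set, and the power map on the basin of infinity. Douady and Hubbard \cite{DH85} showed that the second can be exchanged for any expanding analytic circle map of the same degree, without disturbing the first. This paper is about the effect on parameter space when the circle map becomes parabolic.

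Fix $d\geq2$. Let $P_c(z)=z^d+c$, and let $\cM$ be the \emph{Multibrot set} of parameters $c$ for which the filled Julia set $K_c$ is connected. For $0<\lambda\leq1$ and $\tau\in\C$, define a rational map $f=f_{\lambda,\tau}$ by
\begin{equation}\label{normal_eqn}
\frac{\lambda}{f(z)-1}=\frac{d}{z^d-1}+\tau .
\end{equation}
These are exactly the degree $d$ maps whose only critical points are $0,\infty$ and which fix $1$ with multiplier $\lambda$. Let $\cM_\lambda$ be the set of $\tau$ for which the Fatou component $\cA$ containing $\infty$ is an immediate basin of $1$ and does not contain $0$. Up to the symmetry $z\mapsto1/z$, this is the connectedness locus of the family. We call $K(f):=\widehat\C\setminus\cA$ the filled Julia set of $f$, and $\cM_1$ the \emph{parabolic Multibrot set}.

For $\lambda<1$, straightening identifies $\cM_\lambda$ with $\cM$. For $d=2$, Milnor conjectured that $\cM_1$ is also homeomorphic to $\cM$ \cite{Mil93}. Petersen and Roesch proved this by developing Yoccoz puzzles and parapuzzles for parabolic maps \cite{PR21}. Their theorem is the last step in the identification of the Mandelbrot set inside the Bullett--Penrose family of correspondences \cite{BL24}. The loci $\cM_\lambda$ for general $d$ were studied by Milnor in \cite{Mil00}, and every map in $\cM_1$ can be mated with a Hecke group by an algebraic correspondence \cite{BLLM}. To our knowledge, it has remained open whether $\cM_1$ is homeomorphic to $\cM$ for $d\geq3$, and, even for $d=2$, whether the identifications $\cM\to\cM_\lambda$ converge uniformly as $\lambda\to1$.

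\subsection*{David surgery, and earlier work}
The idea that we borrow is the one behind the simultaneous uniformization theorem of Mj and Mukherjee \cite[\S3.1]{MM24}, which builds on \cite{LMMN}. To glue two conformal dynamical systems, one forgets where they came from and keeps only their boundary circle maps, which need only have the same degree. The topological conjugacy between the circle maps is extended to a David homeomorphism of the disk, and David's theorem makes the glued map holomorphic. In \cite{MM24} the gluing takes place along a circle. We have to glue along Julia sets that may fail to be locally connected or have positive area, with estimates that are locally uniform in $c$.

David surgery was first used to create parabolic points by Ha\"issinsky \cite{Hai98}, who required the relevant repelling point to lie outside the postcritical set. Related results cover Collet--Eckmann quadratic polynomials \cite{BH07} and geometrically finite maps \cite{CT18}. Luo, Lyubich and Mukherjee \cite{LLM24} treat, in all degrees, geometrically finite polynomials and finitely renormalizable polynomials with only repelling cycles, using puzzles and rigidity for the latter.

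\subsection*{Statement of the main theorem}

\begin{theorem}\label{main_thm}
Let $d\geq2$. There is a continuous map $(0,1]\times\cM\to\C$, $(\lambda,c)\mapsto\tau_\lambda(c)$, such that each $\tau_\lambda$ is a homeomorphism from $\cM$ onto $\cM_\lambda$. For $\lambda<1$, its inverse is the straightening map. The map $f=f_{1,\tau_1(c)}$ is related to $P_c$ as follows.
\begin{enumerate}
\item If $P_c$ has no indifferent fixed point, then $P_c|_{K_c}$ is conjugate to $f|_{K(f)}$ by a David homeomorphism $h$ of $\widehat\C$ with $\bar\partial h=0$ a.e.\ on $K_c$.
\item If $P_c$ has an indifferent fixed point of multiplier $\rho$, then either $f$ has a fixed point other than $1$ of multiplier $\rho$, or $\rho=1$ and $1$ is a triple fixed point of $f$.
\end{enumerate}
In particular, $\cM_1$ is homeomorphic to $\cM$, and $\tau_\lambda\to\tau_1$ uniformly on $\cM$ as $\lambda\nearrow1$.
\end{theorem}

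In case (2) we do not prove that the filled Julia sets are conjugate. For $d=2$, the theorem contains a new proof of Milnor's conjecture, which uses neither parapuzzles nor the rigidity of non-renormalizable maps.

\subsection*{A sketch of the proof}
On $\cA$, the map $f_{\lambda,\tau}$ is modeled by a Blaschke product $B_\lambda$. We extend the circle conjugacy from $\zeta^d$ to $B_\lambda$ to the disk, and transfer its Beltrami coefficient to the basin of infinity of $P_c$. The dilatation exceeds a multiple of $n$ only at points whose orbits enter the $n$-th puzzle piece around a certain fixed point. The main estimate (Proposition~\ref{area_prop}) says that these points have exponentially small area, however recurrent the critical point may be.

This defines $\tau_1(c)$ off the boundary of the main hyperbolic component. There, continuity follows from compactness of David homeomorphisms and a rigidity argument adapted from \cite{DH85}, and injectivity follows from Weyl's lemma. On the boundary of the main component we use the Yoccoz inequality instead. Surjectivity is then a consequence of continuity in $\lambda$.

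\subsection*{Organization of the paper}
Section~\ref{background_sec} collects the known results that we use. The area estimate and the matings are in Section~\ref{mating_sec}. Section~\ref{parameter_sec} deals with parameter space and completes the proof of Theorem~\ref{main_thm}.

\section{Bicritical maps and David homeomorphisms}\label{background_sec}

\subsection{The rational maps}\label{family_subsec}
Conjugation by $1/z$ replaces $\tau$ with $d-\lambda-\tau$. An immediate basin of $1$ contains a critical point, of local degree $d$, and is therefore completely invariant. Hence for $\lambda<1$, we have $\tau\in\cM_\lambda$ if and only if $0$ is not in the basin of $1$.

Put $\tau_*:=(d-1)/2$. For $\lambda=1$, Equation~\eqref{normal_eqn} reads
\[
\frac1{f(z)-1}=\frac1{z-1}+(\tau-\tau_*)+O(z-1).
\]
So for $\tau\neq\tau_*$, the point $1$ is a double fixed point of every iterate of $f$, and $\tau\in\cM_1$ if and only if $0$ is not in its basin. Lying in this basin is an open condition on $\tau\ne\tau_*$. We will see in a moment that $\tau_*\in\cM_1$, so $\cM_1$ is closed. If $\tau\neq\tau_*$, then $\tau$ and $d-1-\tau$ cannot both lie in $\cM_1$.

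Any M\"obius map $M$ satisfies $M'(u)M'(v)=(M(u)-M(v))^2/(u-v)^2$. Consequently, if $\zeta\in\C\setminus\{1\}$ is a fixed point of $f_{\lambda,\tau}$ with multiplier $\rho$, then
\begin{equation}\label{fixed_eqn}
\lambda\rho=\Theta(\zeta):=\frac{d^2\zeta^{d-1}}{(1+\zeta+\dots+\zeta^{d-1})^2},\qquad \tau=\frac{\lambda}{\zeta-1}-\frac{d}{\zeta^d-1}.
\end{equation}
Note that $\Theta(1)=1$, $\Theta'(1)=0$, and $|\Theta|>1$ on $\mathbb S^1\setminus\{1\}$.

\subsection{The Blaschke products}
For $\lambda\in[0,1]$, define $p_\lambda\in[0,1]$ and $a_\lambda$ by
\[
\lambda=\frac{d\,p_\lambda^{d-1}}{1+p_\lambda^2+\dots+p_\lambda^{2d-2}},\qquad a_\lambda=\frac{p_\lambda-p_\lambda^d}{1-p_\lambda^{d+1}}\quad\Big(a_1=\frac{d-1}{d+1}\Big),
\]
and let $B_\lambda(\zeta):=(\zeta^d+a_\lambda)/(1+a_\lambda\zeta^d)$. This map fixes $p_\lambda$ with multiplier $\lambda$. For $0<\lambda<1$, it is the only degree $d$ Blaschke product, up to conformal conjugacy, with a single critical point in $\D$ and a fixed point of multiplier $\lambda$ in $\D$. So it models $f_{\lambda,\tau}|_{\cA}$ for all $\tau\in\cM_\lambda$. Also $B_1=f_{1,\tau_*}$. This map has a triple fixed point at $1$, with basins $\D$ and $\widehat\C\setminus\overline\D$, and has no other non-repelling cycle.

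The number $\sigma_\lambda:=B_\lambda'(1)$ lies in $[1,d]$ and equals $1$ only for $\lambda=1$. On $\mathbb S^1$ we have $1\leq|B_\lambda'|\leq d^2$. The critical values of all iterates of $B_\lambda$ lie in $[0,\infty]$.

\subsection{External rays and multipliers}
For $c\in\cM$, let $\Phi_c:\D\to\Omega_c:=\widehat\C\setminus K_c$ be the conformal map with $\Phi_c(\zeta)\sim1/\zeta$ at $0$. It conjugates $\zeta^d$ to $P_c$ and depends continuously on $c$. We write $\phi_c(w):=\Phi_c(e^{2\pi iw})$ for $w$ in the upper half-plane $\HH$, and call $\re w$ and $\im w$ the \emph{angle} and \emph{height} of this point. Let $\beta_c$ be the landing point of the ray of angle $0$.

Let $\cH\subset\cM$ be the set of $c$ for which $P_c$ has an attracting fixed point $\alpha$. Then $\partial\cH$ is the set of $c$ with an indifferent fixed point, and $\overline\cH$ is parametrized by $c=\alpha-\alpha^d$, $|d\alpha^{d-1}|\leq1$. For $c\notin\partial\cH$, the point $\beta_c$ is repelling. We use the following facts.

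\begin{enumerate}[\upshape ({R}-1)]
\item\label{landing} Periodic rays land at repelling or parabolic points. Each such periodic point is the landing point of finitely many periodic rays, all of one period \cite[\S18]{Mil06}.
\item\label{stable} Suppose that a ray of period $q$ of $P_{c_0}$ lands at a repelling point $z_0$. Then there are a disk $D$ centered at $z_0$ and a height $y_0$ with the following properties for all $c\in\cM$ near $c_0$. A branch $\chi_c$ of $P_c^{-q}$ maps $2D$ univalently into itself. The part of the corresponding ray of $P_c$ below height $y_0$ lies in $D$, and is mapped into itself by $\chi_c$. In particular, the closed ray moves continuously with $c$ \cite[Appendix~B]{GM93}.
\item\label{yoccoz} (Pommerenke--Levin--Yoccoz inequality \cite{Pet93}.) Let $f$ be a rational map with a completely invariant attracting basin on which it is conformally conjugate to $B=B_\lambda$, $0\leq\lambda<1$. Let $z$ be a repelling fixed point of $f^p$ with multiplier $\rho$. Suppose that $z$ is the radial limit of the conjugacy at a periodic point $x\in\mathbb S^1$, with combinatorial rotation number $r/q$ in lowest terms. Then for some branch of the logarithm,
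\[
|\log\rho-2\pi ir/q|\leq 2q^{-2}\log|(B^{pq})'(x)|\leq 4p(\log d)/q .
\]
\item\label{fs} (Fatou--Shishikura inequality \cite{Eps99}.) A rational map has at most as many non-repelling cycles as distinct critical points.
\item\label{lc} The set $\cM$ is a full continuum, and is locally connected at every point of $\partial\cH$ \cite{Sch04}.
\end{enumerate}

The rays landing at a fixed point of $P_c$ cut the plane into sectors. A sector that does not contain $0$ maps homeomorphically onto a sector of $d$ times its angular width. So every cycle of sectors includes the critical one, and the rays form a single cycle.

\subsection{David homeomorphisms}
A Beltrami coefficient $\mu$ on $\widehat\C$ is a \emph{David coefficient} if, for some constants $C,\varepsilon>0$, its dilatation $K_\mu=(1+|\mu|)/(1-|\mu|)$ satisfies $\area\{K_\mu>n\}\leq Ce^{-\varepsilon n}$ for all $n\geq 1$. A \emph{David homeomorphism} is an orientation-preserving $W^{1,1}$ homeomorphism with such a coefficient.

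\begin{enumerate}[\upshape ({D}-1)]
\item\label{exist} Every David coefficient is the coefficient of a David homeomorphism $h$, unique up to post-composition with a M\"obius map. The maps $h^{\pm1}$ preserve null sets, and the Jacobian $J_h$ is positive a.e. If $g$ is quasiconformal, then $h\circ g$ is David \cite{Dav88}, \cite[Chapter~20]{AIM09}. Moreover, $h^{-1}\in W^{1,2}$ \cite{HK06}.
\item\label{compact} A sequence of David homeomorphisms with common constants, normalized at three points, has a subsequence that converges uniformly to a David homeomorphism \cite{Tuk91}.
\end{enumerate}
In \ref{compact}, the inequality $|Dh|^2\leq K_\mu J_h$ bounds the derivatives in $L^{3/2}$, so they converge weakly. Hence, if the coefficients converge in measure on some set, then their limit is the coefficient of the limit map on that set.

\section{Mating polynomials with a parabolic circle map}\label{mating_sec}

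\subsection{Extending the circle conjugacies}
For $\lambda\in[0,1]$, there is a unique orientation-preserving circle homeomorphism $\fg_\lambda$ that fixes $1$ and conjugates $\zeta^d$ to $B_\lambda$. Let $g=g_\lambda$ and $b=b_\lambda$ be the lifts of $\fg_\lambda$ and $B_\lambda$ under $t\mapsto e^{2\pi it}$ that fix $0$. They are odd, and $g(dx)=b(g(x))$. Since $g$ is monotone and $g(j/d^n)=b^{-n}(j)$, the map $g_\lambda$ depends continuously on $\lambda$ in the uniform norm. Throughout this subsection, constants depend only on $d$.

For $w=x+iy\in\HH$, let $I=[x-y,x+y]$ and put
\[
\ell(w):=|g(I)|,\qquad \Lambda_\lambda(w):=\max\big\{\ell(w)/|g(I')|:\ I'\subset I \text{ an interval of length } y/2\big\}.
\]
Let $n(w)$ be the largest integer $n\geq0$ such that $\dist(d^kw,\Z)\leq d^{-n}$ for some $k\geq0$, and let $n(w)=0$ if there is none. The next lemma is a pointwise version, uniform in $\lambda$, of the type of distortion estimate used in \cite{LMMN}.

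\begin{lemma}\label{distortion_lem}
We have $\Lambda_\lambda(w)\leq C\min\{n(w)+1,\ 1/(\sigma_\lambda-1)\}$.
\end{lemma}

\begin{proof}
Write $\sigma=\sigma_\lambda$, $t_m:=g(d^{-m})$ and $e(t):=b(t)/t-1$, so that $b(t_{m+1})=t_m$. From $\tan\pi b(t)=(\sigma/d)\tan\pi dt$ we get
\[
b(t)=\sigma t+\tfrac{\pi^2}{3}\sigma(d^2-\sigma^2)t^3+O(t^5).
\]
So $e(t)\asymp\sigma-1+t^2$ for small $t>0$, and $e(s)\leq Ce(t)$ when $s\leq2t$. For large $m$, the $b$-orbit of $t_m$ therefore needs at least a constant multiple of $1/e(t_m)$ steps to exceed $2t_m$. It reaches $t_0=1$ in $m$ steps. Together with compactness for the remaining $m$, this gives
\begin{equation}\label{speed_eqn}
1/e(t_m)\leq C\min\{m,\ 1/(\sigma-1)\}\qquad(m\geq1).
\end{equation}

Let $\delta=1/(5d)$. If $y\geq\delta/d$, then $\Lambda(w)$ is bounded, by compactness and periodicity. Otherwise, choose $N$ with $\delta/d\leq d^Ny<\delta$. Call $k\in\{0,\dots,N\}$ \emph{free} if $\dist(d^kx,\Z)\geq2\delta$. Every $b^{-k}$ extends univalently to each strip $\{j<\re t<j+1\}$, $j\in\Z$. So by Koebe's theorem, $\Lambda(w)\asymp\Lambda(d^kw)$ when $k$ is free. Also $\Lambda(dw)\asymp\Lambda(w)$ for all $w$, as $b$ is uniformly bi-Lipschitz.

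If $N$ is free, we are done. If not, let $k$ be the least index such that none of $k,\dots,N$ is free, and put $m=N-k$. Then $\Lambda(w)\asymp\Lambda(w')$, where $w'=x'+iy'$ is the integer translate of $d^kw$ with $|x'|<2\delta$. Since $2d\delta<1/2$, induction gives $|d^mx'|<2\delta$. Hence $|x'|+y'<d^{-m-1}$. It follows that $m\leq n(w)$ and $\ell(w')\leq2t_{m+1}$.

Let $I'$ be one of the intervals in the definition of $\Lambda(w')$. Up to sign, $d^mI'$ contains a subinterval of $[\delta/8d,1/d]$ of length $\delta/8d$. The interval $[\delta/8d,1/d]$ also contains $[d^{-2},d^{-1}]$, and $b^{-m}$ has bounded distortion on its $g$-image. So
\[
|g(I')|\gtrsim t_{m+1}-t_{m+2}=t_{m+2}\,e(t_{m+2})\gtrsim t_{m+1}\,e(t_{m+2}).
\]
The lemma now follows from \eqref{speed_eqn}.
\end{proof}

We extend $g$ to $\HH$ by the Beurling--Ahlfors formula \cite{BA56}
\[
E_\lambda(x+iy):=\frac12\int_0^1\big[(1+i)\,g(x+ty)+(1-i)\,g(x-ty)\big]\,dt .
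\]
This is a $C^1$ diffeomorphism of $\HH$ with boundary values $g$. It commutes with $w\mapsto w+1$ and with $w\mapsto-\bar w$. It therefore descends to a homeomorphism of $\overline\D$, again denoted by $\fg_\lambda$, that fixes $0$ and preserves $[0,1]$. The map $\fg_\lambda$ depends continuously on $\lambda$, and so does its derivative on $\D\setminus\{0\}$.

\begin{lemma}\label{extension_lem}
\begin{enumerate}
\item The dilatation of $E_\lambda$ at $w$ is at most $4\Lambda_\lambda(w)$.
\item If $\im w_k\to0$ and $\Lambda_{\lambda_k}(w_k)$ is bounded, then for $\zeta_k=e^{2\pi iw_k}$, the hyperbolic distance in $\D$ between $\fg_{\lambda_k}(\zeta_k^d)$ and $B_{\lambda_k}(\fg_{\lambda_k}(\zeta_k))$ tends to zero.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Put $A_\pm=|g(x\pm y)-g(x)|$ and $\xi_\pm=\int_0^1|g(x\pm y)-g(x\pm ty)|\,dt$. Then
\[
2y\,\partial_xE=(1+i)A_++(1-i)A_-,\qquad 2y\,\partial_yE=(1+i)\xi_+-(1-i)\xi_- .
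\]
Since $A_++A_-=\ell$ and $\ell/2\Lambda\leq\xi_\pm\leq A_\pm$, the dilatation $K$ satisfies
\[
K+\frac1K=\frac{A_+^2+A_-^2+\xi_+^2+\xi_-^2}{A_+\xi_-+A_-\xi_+}\leq4\Lambda .
\]

(2) The number $\ell=\ell(w_k)$ tends to zero. On the complex disk of radius $\ell$ about $g(x)$, the map $b$ is within $O(\ell^2)$ of a real affine map. The extension formula commutes with real affine maps, and $g(dx)=b(g(x))$. So $|E(dw)-b(E(w))|=O(\ell^2)$, whereas $\im E(dw)\gtrsim\ell/\Lambda$.
\end{proof}

\subsection{An area estimate}
Let
\[
\cX:=\big((0,1]\times\cM\big)\setminus\big(\{1\}\times\partial\cH\big).
\]
For $(\lambda,c)\in\cX$, let $\mu_{\lambda,c}$ be the Beltrami coefficient of $\fg_\lambda\circ\Phi_c^{-1}$ on $\Omega_c$, extended by zero to $K_c$.

\begin{prop}\label{area_prop}
Every point of $\cX$ has a neighborhood on which, for some constants $C,\varepsilon>0$,
\[
\area\,\phi_c\big(\{\Lambda_\lambda>n\}\big)\leq Ce^{-\varepsilon n}\qquad(n\geq1).
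\]
In particular, $\mu_{\lambda,c}$ is a David coefficient, with locally uniform constants.
\end{prop}

\begin{proof}
The last assertion follows from the first by Lemma~\ref{extension_lem}. Near a point with $\lambda<1$, the functions $\Lambda_\lambda$ are uniformly bounded by Lemma~\ref{distortion_lem}. By the same lemma, it remains to show that for $c$ near a given $c_0\in\cM\setminus\partial\cH$, the area of $\phi_c(\{n(w)\geq n\})$ decays exponentially in $n$, uniformly in $c$.

If $c_0\in\cH$, then by the $\lambda$-lemma the maps $\Phi_c$ extend to uniformly quasiconformal maps of $\widehat\C$. As $n(w)\geq n$ implies $\im w\leq d^{-n}$, the claim follows from the area distortion bound for quasiconformal maps. So assume $c_0\notin\overline\cH$. From now on, $c\in\cM$ is close to $c_0$, we write $P=P_c$, and constants do not depend on $c$ or $n$.

\smallskip
\noindent\textbf{Step 1: The puzzle.}
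The polynomial $P_{c_0}$ has $d$ repelling fixed points and only $d-1$ fixed rays. By \ref{landing} and \ref{stable}, there is a cycle of $q\geq2$ angles, independent of $c$, whose rays land at a repelling fixed point $\alpha=\alpha_c$. Let $S$ be the sector at $\alpha$ that contains the ray of angle $0$, and let $I\ni0$ be its open interval of angles. The sector $S$ is the critical one, since otherwise it would map homeomorphically onto itself. It is therefore the homeomorphic image of another sector, and does not contain the critical value.

Let $\psi$ be the branch of $P^{-1}$ on $S$ that preserves the ray of angle $0$. Let $V_0$ be the part of $S$ inside the equipotential of height $1$, and put $V_n:=\psi^n(V_0)$. These are nested Jordan domains, and
\[
V_n\cap\Omega_c=\phi_c\big(d^{-n}(I\times(0,1))\big).
\]
A \emph{puzzle piece of depth $j$} is a component of the $P^j$-preimage of a sector truncated at height $1$. Two pieces are disjoint, or else the deeper one is contained in the other. The set $V_n$ is a piece of depth $n$. Define
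\[
\cE_n:=\bigcup_{k\geq0}P^{-k}(V_n).
\]
These sets decrease and are uniformly bounded. There is an $n_0$ such that $n(w)\geq n+n_0$ implies $\phi_c(w)\in\cE_n$. So it suffices to prove that
\begin{equation}\label{decay_eqn}
\area\cE_{n+1}\leq C\area(\cE_n\setminus\cE_{n+1}).
\end{equation}

\smallskip
\noindent\textbf{Step 2: The boundary of $V_0$.}
We claim that there is an $\eta\in(0,1)$ such that
\begin{equation}\label{cone_eqn}
B(u,\eta|u-\alpha|)\cap\cE_1=\emptyset\qquad\text{for all }u\in\partial V_0\setminus\{\alpha\}.
\end{equation}
Consider the union in $\HH$ of $\{\im w\geq1\}$ and the vertical lines over the angles of the rays landing at $\alpha$. This set is forward invariant under the isometry $w\mapsto dw$. It lies at positive hyperbolic distance from $d^{-1}(I\times(0,1))+\Z$, because $d^{-1}\overline I\subset I$. So the image of a definite hyperbolic neighborhood of it misses $\cE_1$. By Koebe's theorem, a disk about $u$ of radius comparable to $\dist(u,K_c)$ misses $\cE_1$.

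It remains to see that $\dist(u,K_c)\gtrsim|u-\alpha|$. Take $y_0$ and $\chi_c$ from \ref{stable}. For $u$ of height at least $d^{-q}y_0$, the distance to $K_c$ is bounded below. Every other $u$ is the image of such a point in $D$ under an iterate of $\chi_c$, and these iterates have bounded distortion on compact subsets of $2D$. This proves \eqref{cone_eqn}.

\smallskip
\noindent\textbf{Step 3: Porosity in $V_0$.}
We claim that each $x\in V_0\cap\cE_1$ lies within bounded hyperbolic distance in $V_0$ of the center of a hyperbolic disk of definite radius that misses $\cE_1$.

For $v\in V_0$, put $s(v):=\dist(v,\partial V_0)/|v-\alpha|$. By \eqref{cone_eqn}, we have $s\geq\eta/2$ on $V_0\cap\cE_1$. The circle through $x$ centered at $\alpha$ must leave $V_0$, since $V_0$ is simply connected and omits $\alpha$. Follow this circle from $x$ to the first point $y$ with $s(y)=\eta/8$. The arc traversed has hyperbolic length at most $32\pi/\eta$. On the Euclidean disk $B(y,\dist(y,\partial V_0))$, we have $s\leq(\eta/4)/(1-\eta/8)<\eta/2$. So this disk misses $\cE_1$, and it contains a hyperbolic disk about $y$ of universal radius.

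\smallskip
\noindent\textbf{Step 4: Pulling back.}
Let $z\in\cE_{n+1}$. Let $k$ be the first time with $P^k(z)\in V_n$, and let $U$ be the component of $P^{-k}(V_n)$ that contains $z$. For $i<k$, the piece $P^i(U)$ is deeper than $V_n$ and is not contained in it, so it is disjoint from $V_n$. It follows that $U,P(U),\dots,P^k(U)$ are pairwise disjoint: if $P^i(U)\subset P^j(U)$ with $i<j\leq k$, then $P^{i+k-j}(U)\subset V_n$. Therefore
\[
F:=P^{k+n}:U\to V_0
\]
is a proper map of degree at most $d$. A point of $U\cap\cE_{n+1}$ enters $V_{n+1}$ at some time $j\geq k$, and lies in $V_1$ at time $j+n$. Hence $F(U\cap\cE_{n+1})\subset\cE_1$.

Apply Step 3 to $x=F(z)$ to get a point $y$. In Riemann coordinates $F$ is a Blaschke product, so
\[
\tanh\tfrac12d_{V_0}(F(z),y)=\prod_{y'\in F^{-1}(y)}\tanh\tfrac12d_U(z,y'),
\]
with at most $d$ factors. Thus some $y'\in F^{-1}(y)$ is within bounded hyperbolic distance of $z$ in $U$. By the Schwarz lemma, a hyperbolic disk of definite radius about $y'$ misses $\cE_{n+1}$. Koebe's theorem now gives a Euclidean disk $D_z\subset\cE_n\setminus\cE_{n+1}$ such that $z\in A\cdot D_z$, for a constant $A$.

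By the Vitali covering lemma, there is a disjoint subfamily of the disks $D_z$ whose dilates by the factor $2A+3$ cover $\cE_{n+1}$. This proves \eqref{decay_eqn}.
\end{proof}

\subsection{The conformal matings}
For $(\lambda,c)\in\cX$, let $x_{\lambda,c}:=\Phi_c(\fg_\lambda^{-1}(p_\lambda))$. This point lies on the closed ray of angle $0$, and $x_{1,c}=\beta_c$. It differs from $0$ and $\infty$, and by \ref{stable} it is continuous on $\cX$. Let $h_{\lambda,c}$ be the David homeomorphism with coefficient $\mu_{\lambda,c}$ that fixes $0$ and $\infty$ and sends $x_{\lambda,c}$ to $1$. Then
\[
\Psi_{\lambda,c}:=h_{\lambda,c}\circ\Phi_c\circ\fg_\lambda^{-1}:\D\to\widehat\C
\]
is conformal, with $\Psi_{\lambda,c}(0)=\infty$. Since $a_\lambda\neq p_\lambda$, we may define
\begin{equation}\label{tau_eqn}
\tau_\lambda(c):=\frac{\lambda}{\Psi_{\lambda,c}(a_\lambda)-1}.
\end{equation}

\begin{prop}\label{mating_prop}
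Let $(\lambda,c)\in\cX$ and $f=f_{\lambda,\tau_\lambda(c)}$. Then $\tau_\lambda(c)\in\cM_\lambda$, $\cA=\Psi_{\lambda,c}(\D)$, and
\begin{equation}\label{conj_eqn}
f\circ h_{\lambda,c}=h_{\lambda,c}\circ P_c\ \text{ on }K_c,\qquad f\circ\Psi_{\lambda,c}=\Psi_{\lambda,c}\circ B_\lambda\ \text{ on }\D .
\end{equation}
For $\lambda<1$, the map $h_{\lambda,c}|_{K_c}$ extends to a hybrid conjugacy near $K_c$, and $\tau_\lambda(\cM)=\cM_\lambda$.
\end{prop}

\begin{proof}
The case $\lambda<1$ is the surgery of \cite[Chapter~I]{DH85}, which we recall. The circle map $\fg_\lambda$ has a quasiconformal extension $\tilde\fg$ to $\D$ that conjugates $\zeta^d$ to $B_\lambda$ near $\mathbb S^1$. Replace $P_c$ on $\Omega_c$ with $\Phi_c\tilde\fg^{-1}B_\lambda\tilde\fg\Phi_c^{-1}$. The new map preserves the coefficient that equals that of $\tilde\fg\circ\Phi_c^{-1}$ on $\Omega_c$ and vanishes on $K_c$. A quasiconformal map $\tilde h$ with this coefficient conjugates it to a bicritical rational map $f$, which we normalize as in \eqref{normal_eqn}.

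The map $\Phi_c\tilde\fg^{-1}\fg_\lambda\Phi_c^{-1}$ is quasiconformal with trivial ideal boundary values, so it moves points by a bounded hyperbolic distance in $\Omega_c$. It therefore extends by the identity on $K_c$ to a quasiconformal map of $\widehat\C$ \cite[Chapter~I, Lemma~2]{DH85}. Composing $\tilde h$ with this map gives $h_{\lambda,c}$. This proves \eqref{conj_eqn}, and $f(\infty)=\Psi_{\lambda,c}(a_\lambda)$ identifies the parameter of $f$ with \eqref{tau_eqn}. The reverse surgery is straightening. It applies to every parameter in $\cM_\lambda$, so $\tau_\lambda$ is onto.

Now fix $c\notin\partial\cH$ and let $\lambda\nearrow1$. Then $\mu_{\lambda,c}\to\mu_{1,c}$ a.e. By Proposition~\ref{area_prop}, \ref{exist} and \ref{compact}, we have $h_{\lambda,c}\to h_{1,c}$ uniformly. Hence $\tau_\lambda(c)\to\tau_1(c)$, and \eqref{conj_eqn} passes to the limit. The domain $\Psi_{1,c}(\D)$ is completely invariant, and orbits in it converge to $h_{1,c}(\beta_c)=1$. The iterated preimages of $1$ are dense in its boundary. So it is an immediate basin of $1$, and it contains $\infty$ but not $0$.
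\end{proof}

\section{The parabolic Multibrot set}\label{parameter_sec}

\subsection{Continuity away from the main component}
The filled Julia set does not depend continuously on $c$, so the maps $h_{\lambda,c}$ need not do so either. We show that the discrepancy is confined to $K_c$.

\begin{prop}\label{cont_prop}
The map $(\lambda,c)\mapsto\tau_\lambda(c)$ is continuous on $\cX$.
\end{prop}

\begin{proof}
Let $(\lambda_k,c_k)\to(\lambda,c)$ in $\cX$, and write $h_k,\Psi_k,f_k$ for the associated maps. By Proposition~\ref{area_prop} and \ref{compact}, we may assume that $h_k$ converges uniformly to a David homeomorphism $h$, normalized like $h_{\lambda,c}$. The coefficient of $h$ is $\mu_{\lambda,c}+\nu$, where $\nu$ is supported on $K_c$. By \eqref{tau_eqn}, the maps $f_k$ converge to a map $f$ of the form \eqref{normal_eqn}, and it suffices to show that $h=h_{\lambda,c}$ on $\Omega_c$.

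\smallskip
\noindent\textbf{Case 1: $c\in\Int\cM$.}
Write $\Phi_c(\zeta)=1/\zeta+\sum_{n\geq0}u_n(c)\zeta^n$. Then $\area K_c=\pi(1-\sum n|u_n(c)|^2)$ for Euclidean area. The map $c\mapsto(\sqrt n\,u_n(c))_n$ is bounded in $\ell^2$ and has holomorphic coordinates, so it is norm continuous on $\Int\cM$. Hence $\area K_{c_k}\to\area K_c$. Since $K_{c_k}$ eventually lies in any given neighborhood of $K_c$, we get $\area(K_c\setminus K_{c_k})\to0$. So $\nu=0$ and $h=h_{\lambda,c}$.

\smallskip
\noindent\textbf{Case 2: $c\in\partial\cM$.}
We first show that $f\circ h=h\circ P_c$ a.e.\ on $K_c$. Let $z\in K_c$. If $z\in K_{c_k}$ for infinitely many $k$, the identity at $z$ follows from \eqref{conj_eqn}. Otherwise, $z=\phi_{c_k}(w_k)$ for large $k$, with $\im w_k\to0$. By Proposition~\ref{area_prop} and Fatou's lemma, for almost every such $z$ the numbers $\Lambda_{\lambda_k}(w_k)$ are bounded along a subsequence. Along it, Lemma~\ref{extension_lem} shows that the hyperbolic distance in $\Psi_k(\D)$ between $h_k(P_{c_k}(z))$ and $f_k(h_k(z))$ tends to zero. The complements $h_k(K_{c_k})$ are continua whose diameters are bounded below, so the spherical distance also tends to zero.

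Sobolev maps that agree a.e.\ on a set have the same derivatives a.e.\ on it. Thus $\nu$ is $P_c$-invariant, and so is its truncation $\nu_j:=\nu\cdot\mathbf 1_{\{|\nu|\leq1-1/j\}}$. For $t$ in a neighborhood of $\overline\D$, let $G_t$ be the quasiconformal map with coefficient $t\nu_j$ that fixes $0$ and is tangent to the identity at $\infty$. It conjugates $P_c$ to $P_{c(t)}$, where $c(t)=G_t(c)$ is holomorphic and takes values in $\cM$. As $c(0)\in\partial\cM$, the function $c(t)$ is constant. So $G_1$ maps $\Omega_c$ conformally onto itself, and is the identity on $\overline{\Omega_c}$.

Consequently, $h_{\lambda,c}\circ G_1$ is the normalized David homeomorphism with coefficient $\mu_{\lambda,c}+\nu_j$, and it agrees with $h_{\lambda,c}$ on $\Omega_c$. As $j\to\infty$, these coefficients converge a.e.\ to that of $h$, and are dominated by it in modulus. By \ref{exist} and \ref{compact}, the maps converge to $h$. Hence $h=h_{\lambda,c}$ on $\Omega_c$.
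\end{proof}

\subsection{The boundary of the main component}

\begin{lemma}\label{periodic_lem}
Let $c_k\to c_0\in\partial\cH$, with $c_k\in\cM$. Let $\rho_0$ be the multiplier of the indifferent fixed point $\alpha_0$ of $P_{c_0}$. Let $p$ be the order of $\rho_0$ if it is a root of unity, and $p=1$ otherwise. After passing to a subsequence, there are fixed points $z_k\to\alpha_0$ of $P_{c_k}^p$ which are either all non-repelling, or all repelling with ray periods tending to infinity.
\end{lemma}

\begin{proof}
Let $m$ be the number of periodic rays of $P_{c_0}$ that land at $\alpha_0$. Then $m=p$ in the parabolic case, and $m=0$ otherwise. In both cases, at least $m+1$ fixed points of $P_{c_k}^p$, counted with multiplicity, tend to $\alpha_0$.

If the lemma fails, then for large $k$ these points are repelling, hence distinct, and have bounded ray periods. Along a subsequence, we get $m+1$ periodic angles, independent of $k$, whose rays land at them. For $P_{c_0}$, one of these rays lands at a point other than $\alpha_0$. That point is repelling, since $P_{c_0}$ has only one non-repelling cycle in $\C$. This contradicts \ref{stable}.
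\end{proof}

\begin{prop}\label{boundary_prop}
The map $(\lambda,c)\mapsto\tau_\lambda(c)$ extends continuously to $(0,1]\times\cM$. The extension $\tau_1$ is injective on $\partial\cH$ and satisfies part (2) of Theorem~\ref{main_thm}.
\end{prop}

\begin{proof}
Fix $c_0\in\partial\cH$, and let $\alpha_0,\rho_0,p$ be as in Lemma~\ref{periodic_lem}. Let $Z\subset\widehat\C$ be the cluster set of $\tau_\lambda(c)$ as $(\lambda,c)\to(1,c_0)$ with $\lambda<1$. By \ref{lc} and Proposition~\ref{cont_prop}, the set $Z$ is connected. We show that it is finite.

Let $T$ be the set of $\tau$ for which $f_{1,\tau}^p$ has a fixed point other than $1$ with multiplier $1$ or $\rho_0^p$. This is a constructible subset of $\C$. It misses a neighborhood of $d-1$ by \ref{fs}, because $f_{1,d-1}$ fixes the critical point $0$. So $T$ is finite.

Suppose that $\tau_{\lambda_k}(c_k)\to\tau\in Z\cap\C$, with $(\lambda_k,c_k)\to(1,c_0)$ and $\lambda_k<1$. Take $z_k$ from Lemma~\ref{periodic_lem}, and put $z_k':=h_k(z_k)$ and $\beta_k':=h_k(\beta_{c_k})$. We may assume that both sequences converge. We make two observations.
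\begin{itemize}
\item The multiplier of $f_k^p$ at $z_k'$ tends to $\rho_0^p$. Indeed, hybrid conjugacies preserve attracting and indifferent multipliers (see \cite{Nai83} for the latter). If instead $z_k$ is repelling, then $z_k$ and $z_k'$ have the same combinatorial rotation number $r_k/q_k$, with $q_k\to\infty$. By \ref{yoccoz}, both multipliers are within $O(1/q_k)$ of $e^{2\pi ir_k/q_k}$.
\item The multiplier $\rho_k$ of $f_k$ at $\beta_k'$ tends to $1$. Indeed, either $\rho_k=1$, or \ref{yoccoz} gives $|\log\rho_k|\leq2\log\sigma_{\lambda_k}\to0$.
\end{itemize}
If $z_k'$ or $\beta_k'$ has a limit other than $1$, then $\tau\in T$. Suppose that both tend to $1$. Neither equals $1$, which lies in $\cA$. For large $k$, they can coincide only if $\beta_{c_k}$ is parabolic, and then $\beta_k'$ is a multiple fixed point. So at least three fixed points of $f_k^p$, counted with multiplicity, tend to $1$. This forces $\tau=\tau_*$. Thus $Z\subset T\cup\{\tau_*,\infty\}$, and $Z$ is a single point.

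We identify this point by approaching $c_0$ from within $\cH$. For $\lambda<1$ and $c=\alpha-\alpha^d\in\cH$, the point $\zeta:=h_{\lambda,c}(\alpha)$ is the only attracting fixed point of $f_{\lambda,\tau_\lambda(c)}$ other than $1$. It depends continuously on $(\lambda,\alpha)$, and it vanishes for $\alpha=0$. By \eqref{fixed_eqn}, we have $\Theta(\zeta)=\lambda d\alpha^{d-1}$. Since $|\Theta|\geq1$ on $\mathbb S^1$, it follows that $\zeta\in\D$. Let $\vartheta$ be a holomorphic $(d-1)$-st root of $\Theta$ on $\D$. By connectedness,
\[
\vartheta(\zeta)=\omega(\lambda d)^{1/(d-1)}\alpha
\]
for a root of unity $\omega$ that does not depend on $(\lambda,\alpha)$.

Let $(\lambda,\alpha)\to(1,\alpha_0)$ along a sequence for which $\zeta\to\zeta_0$. Then $\Theta(\zeta_0)=\rho_0$, so $\zeta_0\in\D\cup\{1\}$. The point $\zeta_0$ determines $\alpha_0$, through $\vartheta(\zeta_0)=\omega d^{1/(d-1)}\alpha_0$. If $\zeta_0\neq1$, then by \eqref{fixed_eqn} the point of $Z$ is a finite parameter $\tau$, and $f_{1,\tau}$ fixes $\zeta_0$ with multiplier $\rho_0$. If $\zeta_0=1$, then $\rho_0=1$. In this case $\Theta'(1)=0$ gives $1-\lambda\leq|1-\Theta(\zeta)|=O(|\zeta-1|^2)$, so
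\[
\tau_\lambda(c)=\frac{\lambda-1}{\zeta-1}+\Big(\frac1{\zeta-1}-\frac d{\zeta^d-1}\Big)\longrightarrow\tau_* .
\]

Define $\tau_1(c_0)$ to be the point of $Z$. At every point of $(0,1]\times\cM$, the extended map equals its limit along the dense subset $(0,1)\times\cM$. So it is continuous. Finally, $\tau_1(c_0)$ determines $\zeta_0$, and hence $c_0$. Indeed, if $\tau_1(c_0)=\tau_*$, then $\zeta_0=1$. Otherwise, by \ref{fs}, $\zeta_0$ is the unique non-repelling fixed point other than $1$.
\end{proof}

\subsection{Injectivity}

\begin{prop}\label{injective_prop}
For every $\lambda\in(0,1]$, the map $\tau_\lambda$ is injective on $\cM$.
\end{prop}

\begin{proof}
Suppose that $\tau_\lambda(c_1)=\tau_\lambda(c_2)$, and let $f$ be the corresponding map. Assume first that both $(\lambda,c_j)$ lie in $\cX$, and write $h_j,\Psi_j$ for the associated maps. The automorphism $\Psi_2^{-1}\circ\Psi_1$ of $\D$ fixes $0$ and $a_\lambda$, so it is the identity. Hence the homeomorphism $G:=h_2^{-1}\circ h_1$ equals $\Phi_{c_2}\circ\Phi_{c_1}^{-1}$ on $\Omega_{c_1}$.

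For a smooth function $u$ and a bounded domain $W\subset\C$, the Cauchy--Schwarz inequality gives
\[
\int_W|D(u\circ h_1)|\leq\Big(\int_{h_1(W)}|Du|^2\Big)^{1/2}\Big(\int_WK_{\mu_{\lambda,c_1}}\Big)^{1/2}.
\]
By \ref{exist}, we can approximate $h_2^{-1}$ by smooth functions, both locally uniformly and in $W^{1,2}_{\mathrm{loc}}$. It follows that $G\in W^{1,1}_{\mathrm{loc}}$ and that the chain rule holds for it. Now $\bar\partial h_1=0$ a.e.\ on $K_{c_1}$, and $\bar\partial h_2^{-1}=0$ a.e.\ on $K(f)$, and $h_1^{\pm1}$ preserve null sets. So $\bar\partial G=0$ a.e., and $G$ is conformal by Weyl's lemma. It fixes $0$ and is tangent to the identity at $\infty$, so it is the identity. Thus $\Phi_{c_1}=\Phi_{c_2}$, and $c_1=c_2$.

By Proposition~\ref{boundary_prop}, it remains to exclude the case $\lambda=1$, $c_1\notin\partial\cH$, $c_2\in\partial\cH$. Let $\zeta_0$ be the indifferent fixed point of $f$ attached to $c_2$ in the proof of that proposition. Every neighborhood of $\zeta_0$ contains the forward orbit of some point of $K(f)\setminus\{\zeta_0\}$. For $\zeta_0=1$ this holds because $f=B_1$. For $\zeta_0\neq1$, it follows from the local dynamics at parabolic and Siegel points, and from P\'erez-Marco's theorem on invariant continua at Cremer points \cite{PM97}. So $h_1^{-1}(\zeta_0)$ is a non-repelling fixed point of $P_{c_1}$. As $c_1\notin\partial\cH$, it is attracting. But then $h_1$ is a conformal conjugacy near it, and $\zeta_0$ is attracting. This is a contradiction.
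\end{proof}

\subsection{Surjectivity, and proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{main_thm}]
By Propositions~\ref{boundary_prop} and~\ref{injective_prop}, the map $(\lambda,c)\mapsto\tau_\lambda(c)$ is continuous, and each $\tau_\lambda$ embeds $\cM$ in $\C$. Propositions~\ref{mating_prop} and~\ref{boundary_prop} give the remaining assertions, except that $\cI:=\tau_1(\cM)$ equals $\cM_1$. Since $\cM_1$ is closed and contains $\tau_1(\cM\setminus\partial\cH)$, we have $\cI\subset\cM_1$.

We claim that $\partial\cM_1\setminus\{\tau_*\}\subset\cI$. Let $\tau'$ belong to the left side, and let $N\not\ni\tau_*$ be a small disk about it. Suppose that the functions $\gamma_n(\tau):=f_{1,\tau}^n(0)$ form a normal family on $N$. They converge to $1$ on the non-empty open set $N\setminus\cM_1$, hence locally uniformly on $N$. At $\tau'$, the point $0$ is not in the basin of $1$, so $\gamma_n(\tau')=1$ for some $n$. The function $\gamma_n$ is non-constant. As $f_{1,\tau}$ is tangent to the identity at $1$, the first non-zero Taylor coefficient of $\gamma_m-1$ at $\tau'$ is the same for all $m\geq n$. This contradicts $\gamma_m\to1$.

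So the family is not normal. Choose a repelling cycle of $f_{1,\tau'}$ of period at least three. If $N$ is small, the cycle moves holomorphically with $(\lambda,\tau)$, for $\tau\in N$ and $\lambda$ near $1$. By Montel's theorem, there is a $\tau''\in N$ at which some $\gamma_n$ lands on this cycle. The relation does not hold throughout $N$, since the family would then be normal. By Hurwitz's theorem, for $\lambda<1$ close to $1$ there are parameters $\tau''_\lambda\to\tau''$ for which the orbit of $0$ under $f_{\lambda,\tau''_\lambda}$ lands on the cycle. Then $\tau''_\lambda\in\cM_\lambda=\tau_\lambda(\cM)$. Compactness of $\cM$ and joint continuity give $\tau''\in\cI$. As $N$ is arbitrarily small and $\cI$ is closed, the claim follows.

The set $\cI$ is homeomorphic to the full continuum $\cM$, so by Alexander duality it does not separate the plane. Hence $W:=\C\setminus(\cI\cup\{\tau_*\})$ is connected. By the claim, $W$ is either contained in $\cM_1$ or disjoint from it. For large $\tau$, both $\tau$ and $d-1-\tau$ lie in $W$, and they cannot both lie in $\cM_1$. Therefore $\cM_1\setminus\{\tau_*\}\subset\cI$.

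Finally, for $0<\zeta<1$, Equation~\eqref{fixed_eqn} with $\lambda=1$ gives a parameter $\tau$ for which $\zeta$ is an attracting fixed point. One of $\tau$ and $d-1-\tau$ then lies in $\cM_1\setminus\{\tau_*\}$, and both tend to $\tau_*$ as $\zeta\to1$. So $\tau_*\in\cI$, and $\cI=\cM_1$.
\end{proof}

\noindent We end with two questions.

\subsection*{Indifferent fixed points}
The proof of Proposition~\ref{area_prop} needs a puzzle when $c\notin\cH$, and we avoided the parameters in $\partial\cH$ by arguing with multipliers.

\begin{question}
For $c\in\partial\cH$, is $P_c|_{K_c}$ always topologically conjugate to the restriction of $f_{1,\tau_1(c)}$ to its filled Julia set?
\end{question}

\subsection*{Other parabolic circle maps}
The factor Bowen--Series maps of \cite{MM24} may have several parabolic cycles on the circle. Their matings with polynomials are algebraic functions, and not in general rational maps.

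\begin{question}
For a factor Bowen--Series map of degree $d$, does mating with $P_c$ extend to an embedding of $\cM$ in the associated space of algebraic correspondences?
\end{question}

\end{document}
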